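\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Curves of badly approximable numbers]{Curves of badly approximable numbers over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hines proved that the circle cut out by an anisotropic indefinite binary Hermitian form over an imaginary quadratic field $K$ consists of numbers badly approximable over $K$. We find the exact smoothness at which the converse holds. A curve of badly approximable numbers which is $C^{2,\alpha}$ for every $\alpha<1$ lies on one of these circles. For each fixed $\alpha<1$, however, every smooth closed curve is a $C^{2,\alpha}$ limit of curves consisting entirely of badly approximable numbers. On an arbitrary rectifiable curve, almost every badly approximable point lies on one of the circles, and we compute its approximation constant.

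We also determine the number fields over which curves of badly approximable vectors exist: they are the fields of even degree.
\end{abstract}
\maketitle

\section*{Introduction}

Let $K$ be an imaginary quadratic field with ring of integers $\OO$. The quality of approximation to $z\in\C$ by elements of $K$ is measured by the \textit{approximation constant}
$$
\lambda(z)=\liminf_{q\in\OO,\ |q|\to\infty}\ \min_{p\in\OO}|q||qz-p|.
$$
One calls $z$ \textit{badly approximable} over $K$, and we write $z\in\Bad$, if $\lambda(z)>0$. Equivalently, $z$ belongs for some $c>0$ to the closed set
$$
\Bad(c)=\{z\in\C : |z-p/q|\geq c/|q|^2 \text{ for all } p,q\in\OO,\ q\neq0\}.
$$
For Euclidean $K$ these are the irrational numbers whose nearest integer continued fractions have bounded partial quotients (\cite{Hi1}, Theorem 1).

Unlike its counterpart in the real line, $\Bad$ contains curves. Say that a circle is \textit{anisotropic} if its center is in $K$ and the square of its radius is a rational number which is not a norm from $K$. These are the zero sets of the anisotropic indefinite binary Hermitian forms over $K$. Building on examples of Hensley \cite{Hen} and of Bosma and Gruenewald \cite{BG} over $\Q(\sqrt{-1})$, Hines proved that every anisotropic circle is contained in $\Bad$ (\cite{Hi1}, Theorem 5). In \cite{Hi2} he gave an effective proof in the style of Liouville and extended the result to CM fields. Dani and Sahasrabudhe \cite{DS1}, \cite{DS2} obtained the circles from more general continued fraction algorithms.

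In the converse direction, Margulis's solution of the Oppenheim conjecture \cite{Ma} implies that no other circle lies in a set $\Bad(c)$. Shah's equidistribution theorem for $C^3$ curves \cite{Sh2} implies that almost every badly approximable point of such a curve lies on an anisotropic circle. From this one can deduce that a $C^3$ curve in $\Bad$ is circular.

Our main purpose is to decide exactly when the circles of Hines account for all curves in $\Bad$. Throughout, a curve is parametrized by an interval or a circle, and a differentiable curve is required to have nowhere vanishing derivative. The following results hold for every imaginary quadratic field.
\begin{itemize}
\item{\textbf{(Theorem \ref{thm:ae})}}
For almost every point $z$ of a rectifiable curve, either $\lambda(z)=0$, or $z$ lies on an anisotropic circle and $\lambda(z)$ is the normalized minimum of its Hermitian form.
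\item{\textbf{(Theorem \ref{thm:uniform})}}
A differentiable curve lies in $\Bad(c)$ for some $c>0$ if and only if it lies on an anisotropic circle.
\item{\textbf{(Theorem \ref{thm:rigid})}}
A curve which is $C^{2,\alpha}$ for every $\alpha<1$ lies in $\Bad$ if and only if it lies on an anisotropic circle.
\item{\textbf{(Theorem \ref{thm:flex}, Corollary \ref{cor:modulus})}}
For every $\alpha<1$, every smooth closed curve is a $C^{2,\alpha}$ limit of closed $C^{2,\alpha}$ curves lying in $\Bad$. Together with Theorem \ref{thm:rigid}, this settles the question for every modulus of continuity of the curvature.
\end{itemize}

Our second purpose is to find the full range of number fields over which such curves occur. We use the notion of badly approximable vector in $F\otimes\R$ from \cite{EGL} and \cite{Hi2}, where $F$ is a number field.
\begin{itemize}
\item{\textbf{(Theorem \ref{thm:fields})}}
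If $[F:\Q]$ is even, there are real algebraic arcs of vectors badly approximable over $F$. If $[F:\Q]$ is odd, the badly approximable vectors meet every rectifiable curve in a set of length zero.
\end{itemize}

The idea of magnifying a curve and applying the rigidity of unipotent flows to its tangent line is that of \cite{Sh2}. We combine it with a separation property of anisotropic circles, which lets us follow one circle through many scales. This gives a conclusion at individual points, and it gives the dimension bound (Proposition \ref{prop:dim}) on which Theorem \ref{thm:rigid} rests.

Hines also asks whether every badly approximable \textit{algebraic} number of degree greater than two over $K$ lies on an anisotropic circle. We do not answer this. Restricted to real numbers, a positive answer would be the conjecture that algebraic numbers of degree at least three have unbounded partial quotients.

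\section*{Hermitian forms with positive minimum and their circles}

As in \cite{Hi1}, write a binary Hermitian form and its determinant as
$$
H(p,q)=A|p|^2-B\overline{p}q-\overline{B}p\overline{q}+C|q|^2,\qquad \Delta(H)=AC-|B|^2,
$$
with $A,C\in\R$ and $B\in\C$. The form is \textit{integral} if $A,C\in\Z$ and $B\in\OO$, and \textit{anisotropic} if it has no zero in $P^1(K)$. If $\Delta(H)<0$, the zero set $Z=Z(H)$ is a circle or a line, and it determines $H$ up to a real factor. Define its \textit{normalized minimum}
$$
m(Z)=\frac{\inf\{|H(v)| : v\in\OO^2\setminus\{0\}\}}{2\sqrt{-\Delta(H)}},
$$
and let $\CC(c)$ be the collection of all $Z$ with $m(Z)\geq c$. Every anisotropic circle has $m(Z)>0$. There are countably many anisotropic circles. They are dense among all circles, since we may take any center in $K$ and any radius in $\Q_{>0}\sqrt{\ell}$ with $\ell$ an inert prime.

The first lemma is essentially known. Minima of rational Hermitian forms were studied in detail by Vulakh \cite{Vu}, and their connection with complex approximation constants appears already in \cite{Sc}. We deduce it from two standard results.
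\begin{itemize}
\item (\cite{Ma}) A non-degenerate indefinite real quadratic form in $n\geq3$ variables which is bounded away from zero on $\Z^n\setminus\{0\}$ is proportional to a rational form.
\item (\cite{Ca}, Chapter 9, Theorem 1.5) A non-degenerate indefinite integral quadratic form in $n\geq4$ variables represents over $\Z$ every non-zero integer that it represents over the $\pi$-adic integers for all primes $\pi$.
\end{itemize}

\begin{lemma}\label{lemma:finite}
For every $c>0$ there is an $N_c$ such that each $Z\in\CC(c)$ is the zero set of an anisotropic integral form $H$ with $-\Delta(H)\leq N_c$. In particular, for any $R>0$, only finitely many circles in $\CC(c)$ of radius at least $R$ meet a given bounded set.
\end{lemma}
\begin{proof}
A form $H$ defining $Z$ is a quadratic form of signature $(2,2)$ on $\OO^2\cong\Z^4$. By Margulis's theorem we can scale it so that its values on $\OO^2$ generate $\Z$. Then $A,C\in\Z$ and $B$ is in the inverse different, so $DH$ is integral, where $D$ is the discriminant of $K$. It is anisotropic because $m(Z)>0$.

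By the Chinese remainder theorem, some value $n=H(v)$ is prime to $2D$. The quadratic character $\chi$ of $K$ is odd, so after changing the sign of $H$ we may assume $\chi(n)=1$. Let $\ell$ be the least prime with $\ell\equiv n\bmod 8D$. It splits in $K$, and it is bounded in terms of $K$ alone. If $\pi\mid2D$, then $\ell/n$ is a square in $\Z_\pi$. If $\pi\nmid2D$, choose $v'$ with $\pi\nmid H(v')$. Then $\ell/H(v')$ is a norm from $\OO\otimes\Z_\pi$, because $\pi$ is unramified and either $\ell$ is a $\pi$-adic unit or $\pi=\ell$ splits. Thus $H$ represents $\ell$ over every $\Z_\pi$, hence over $\Z$. It follows that $2c\sqrt{-\Delta(H)}\leq\ell$, which bounds $-\Delta(DH)$.

The circle of an integral form has radius $\sqrt{-\Delta}/|A|$ and center $B/A$. So in the last assertion $\Delta$, $A$ and $B$ are all bounded.
\end{proof}

Call $H$ \textit{normalized} if $\Delta(H)=-1/4$. An example is $H_0(x,y)=\operatorname{Im}(x\overline{y})$, whose zero set is the real line. For normalized $H$ we write $h(w)=H(w,1)$ and regard the gradient $\nabla h(w)=2(Aw-B)$ as a complex number. If $Z=Z(H)$ has center $\zeta$ and radius $R$, then
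\begin{equation}\label{eqn:h}
h(w)=A(|w-\zeta|^2-R^2),\quad |A|=\frac1{2R},\quad |\nabla h(w)|=\frac{|w-\zeta|}{R},\quad |h(w)|\geq\frac{\dist(w,Z)}2.
\end{equation}

A \textit{frame} is a triple $(z,u,r)$ with $z,u\in\C$, $|u|=1$ and $r>0$. We attach to it the matrix
$$
g_{z,u,r}=\begin{pmatrix}u\sqrt r&z/\sqrt r\\0&1/\sqrt r\end{pmatrix},
$$
for which
$$
(H\circ g_{z,u,r})(w,1)=\frac{h(z+urw)}{r}=\frac{h(z)}r+\operatorname{Re}\left(\overline{\nabla h(z)}\,uw\right)+Ar|w|^2.
$$
Hence the quantity
$$
d_Z(z,u,r)=\max\left\{\frac{|h(z)|}{r},\ \min_{\pm}|\nabla h(z)\pm iu|,\ |A|r\right\}
$$
is the distance from $H_0$ to the nearer of $\pm H\circ g_{z,u,r}$, for a fixed norm on the space of Hermitian forms. It is small when $Z$, seen from $z$ at scale $r$, resembles the line $z+\R u$.

\begin{lemma}\label{lemma:sep}
For every $c>0$ there is an $\eta_0\in(0,1]$ such that, for any frame, at most one $Z\in\CC(c)$ satisfies $d_Z(z,u,r)\leq\eta_0$. In particular, distinct anisotropic circles are never tangent.
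\end{lemma}
\begin{proof}
The bilinear form
$$
\langle H,H'\rangle=2(B\overline{B'}+\overline{B}B'-AC'-A'C)
$$
satisfies $\langle H,H\rangle=-4\Delta(H)$, so it is invariant under substitutions $g$ with $|\det g|=1$. Let $H$, $H'$ be normalized forms of two circles in $\CC(c)$. By Lemma \ref{lemma:finite}, $2\sqrt nH$ and $2\sqrt{n'}H'$ are integral for some positive integers $n,n'\leq N_c$. So $\langle H,H'\rangle\in(2\sqrt{nn'})^{-1}\Z$, and these products lie in a closed discrete subset of $\R$ depending only on $c$.

Suppose both circles satisfy the inequality, and choose the signs of $H$, $H'$ accordingly. Then $\langle H,H'\rangle=\langle H_0,H_0\rangle+O(\eta_0)$, so $\langle H,H'\rangle=1$ if $\eta_0$ is small. Thus $\sqrt{nn'}$ is rational, and $\sqrt n(H-H')$ has coefficients in $K$ and determinant zero. After a substitution in $SL_2(K)$ we have $H-H'=t|q|^2$ for some $t\in\R$. Now $0=\langle H,H-H'\rangle=-2tH(1,0)$, and anisotropy gives $t=0$.

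Finally, two circles tangent to $u$ at $z$ both have $d_Z(z,u,r)\to0$ as $r\to0$.
\end{proof}

\section*{Approximation constants along rectifiable curves via rescaling}

For a positive integer $Q$, let $\Bad(c,Q)$ be the closed set of $z$ with $|q||qz-p|\geq c$ for all $p,q\in\OO$ with $|q|\geq Q$. Replacing $(p,q)$ by $(Qp,Qq)$ shows that $\Bad(c,Q)\subseteq\Bad(c/Q^2)$.

We will use Mahler's criterion (\cite{Hi1}, Theorem 4) in the following form. If $g_j\in GL_2(\C)$, $|\det g_j|=1$, and the non-zero vectors of the lattices $g_j\OO^2$ are uniformly bounded away from zero, then along a subsequence there are $\tau_j\in SL_2(\OO)$ such that $g_j\tau_j$ converges.

\begin{lemma}\label{lemma:line}
Let $(z_j,u_j,r_j)$ be frames with $r_j\to0$, and suppose that for every $s\in\R$
\begin{equation}\label{eqn:flat}
\dist(z_j+u_jr_js,\ \Bad(c,Q))=o(r_j).
\end{equation}
Then $\inf_{Z\in\CC(c)}d_Z(z_j,u_j,r_j)\to0$.
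\end{lemma}
\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. Put $g_j=g_{z_j,u_j,r_j}$. Given $s$, choose complex $s_j\to s$ with $w_j=z_j+u_jr_js_j\in\Bad(c,Q)$. For $(p,q)\in\OO^2\setminus\{0\}$, the vector $(x,y)=g_j^{-1}(p,q)$ satisfies
$$
y=q\sqrt{r_j},\qquad |y||x-s_jy|=|q||qw_j-p|.
$$
Therefore
\begin{equation}\label{eqn:alt}
|y||x-s_jy|\geq c/Q^2\quad\text{if }q\neq0,\qquad |x|\geq r_j^{-1/2}\quad\text{if }q=0.
\end{equation}
Taking $s=0$, we see that Mahler's criterion applies to $g_j^{-1}$, and we may assume $g_j^{-1}\tau_j\to g$. A non-zero vector $(x,y)=gv$ of $g\OO^2$ is the limit of the vectors $g_j^{-1}(p_j,q_j)$, where $(p_j,q_j)=\tau_jv$. By \eqref{eqn:alt} we have $y\neq0$, so $|q_j|\to\infty$, and in the limit
\begin{equation}\label{eqn:limit}
|y||x-sy|\geq c\quad\text{for all }(x,y)\in g\OO^2\setminus\{0\}.
\end{equation}
This holds for every $s$ satisfying \eqref{eqn:flat}.

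The minimum of $|y||x-sy|$ over $s\in\R$ is $|H_0(x,y)|$. So the normalized form $H=H_0\circ g$ has $Z(H)\in\CC(c)$. The same is then true of $H_j=H\circ\tau_j^{-1}$, and $H_j\circ g_j=H_0\circ(g\tau_j^{-1}g_j)\to H_0$.
\end{proof}

The circle given by this lemma could a priori change with the scale. Lemma \ref{lemma:sep} prevents this.

\begin{prop}\label{prop:point}
Suppose $|u|=1$ and $\dist(z+ut,\Bad(c,Q))=o(|t|)$ as $t\to0$ in $\R$. Then $z$ lies on a circle in $\CC(c)$ which is tangent to $u$ at $z$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:line}, there are $Z_r\in\CC(c)$ with $d_{Z_r}(z,u,r)\to0$ as $r\to0$. Halving or doubling $r$ changes $d_Z(z,u,r)$ by a factor of at most two. By Lemma \ref{lemma:sep} we therefore have $Z_{r'}=Z_r$ whenever $r$ is small and $r/2\leq r'\leq r$. So $Z_r$ is one circle $Z$ for all small $r$. Now $d_Z(z,u,r)\to0$ gives $h(z)=0$ and $\nabla h(z)=\pm iu$.
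\end{proof}

\begin{theorem}\label{thm:ae}
Let $\gamma$ be a rectifiable curve in $\C$. For almost every point $z$ of $\gamma$ with respect to arc length,
$$
\lambda(z)=\begin{cases}m(Z)&\text{if $z$ lies on an anisotropic circle $Z$,}\\0&\text{if $z$ lies on no anisotropic circle.}\end{cases}
$$
\end{theorem}
\begin{proof}
The lower bound is the Liouville argument of \cite{Hi2}. If $z\in Z$ and $H$ is a normalized form of $Z$, then for $q\neq0$
$$
m(Z)\leq|H(p,q)|=|q|^2|h(p/q)|\leq|q||qz-p|+|A||qz-p|^2,
$$
so that $\lambda(z)\geq m(Z)$.

Parametrize $\gamma$ by arc length, so that $|\gamma'|=1$ almost everywhere. The preimage of a point is then a null set. Only countably many points lie on two anisotropic circles, and we discard their preimages. We also discard the parameters where $\gamma'$ fails to exist or to be a unit vector. Finally, for each rational $c>0$ and each $Q$, we discard the points of $\gamma^{-1}(\Bad(c,Q))$ which are not density points of that set.

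Let $s$ be a remaining parameter and $z=\gamma(s)$, and suppose $\lambda(z)>c>0$ with $c$ rational. Then $z\in\Bad(c,Q)$ for some $Q$. By density, for small $t$ there is a $t'=t+o(|t|)$ with $\gamma(s+t')\in\Bad(c,Q)$, and $\gamma(s+t')=z+\gamma'(s)t+o(|t|)$. Proposition \ref{prop:point} puts $z$ on an anisotropic circle $Z$ with $m(Z)\geq c$. This is the only anisotropic circle through $z$, so letting $c\to\lambda(z)$ gives $m(Z)\geq\lambda(z)$.
\end{proof}

For example, over $\Q(\sqrt{-1})$ almost every point of the circle $|z|^2=3$ has $\lambda(z)=\frac1{2\sqrt3}$. This is the value observed numerically in \cite{Hi1} at the particular point $\sqrt3e^{2\pi i/5}$.

\begin{theorem}\label{thm:uniform}
A differentiable curve lies in $\Bad(c)$ for some $c>0$ if and only if it lies on an anisotropic circle.
\end{theorem}
\begin{proof}
The Liouville inequality above shows that an anisotropic circle lies in some $\Bad(c)$. Conversely, let $\gamma$ be a differentiable curve in $\Bad(c)$. By continuity it suffices to treat a compact interval $J$ interior to its domain. For $Z\in\CC(c)$ put
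$$
J_Z=\{s\in J : (h\circ\gamma)(s)=(h\circ\gamma)'(s)=0\}.
$$
These countably many sets cover $J$ by Proposition \ref{prop:point}, and they are disjoint by Lemma \ref{lemma:sep}. They are closed, because a differentiable function and its derivative both vanish at an accumulation point of zeros of the function. By Sierpi\'nski's theorem, a compact interval has no non-trivial partition into countably many closed sets. Hence $J=J_Z$ for one $Z$.
\end{proof}

Two arcs of anisotropic circles meeting at a corner show that differentiability cannot be weakened to a Lipschitz condition.

\section*{Smooth curves of badly approximable numbers are circular}

We now allow the constant $c$ to vary along the curve. The main step is to bound the dimension of the part of a $C^2$ curve lying in a fixed $\Bad(c)$. For this we need a version of Lemma \ref{lemma:line} for segments.

\begin{lemma}\label{lemma:segment}
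For all $c,\theta>0$ there is a positive integer $k$ with the following property. If $(z,u,r)$ is a frame with $r\leq1/k$, and every point of the segment $[z,z+ur]$ is within $2r/k$ of $\Bad(c)$, then $d_Z(z,u,r)\leq\theta$ for some $Z\in\CC(c)$.
\end{lemma}
\begin{proof}
Otherwise take a counterexample for each $k$. These frames satisfy \eqref{eqn:flat} with $Q=1$ for $s\in[0,1]$. The first part of the proof of Lemma \ref{lemma:line} gives a limit $g$ satisfying \eqref{eqn:limit} for $s\in[0,1]$. The last sentence of that proof gives a contradiction once we show that $Z(H_0\circ g)\in\CC(c)$.

Let $s\in[0,1]$ be such that its M\"obius image $w=g^{-1}\cdot s$ is finite. For $(x,y)=g(p,q)$ we can write
$$
x-sy=e(p-wq),\qquad y=e'(q+\beta(p-wq)),
$$
with constants $e,e',\beta$ and $|ee'|=|\det g|=1$. So \eqref{eqn:limit} gives $\lambda(w)\geq c$. These points $w$ fill an arc of $Z(H_0\circ g)$. By Theorem \ref{thm:ae}, almost all of them lie on circles from the countable family $\CC(c)$. One of those circles has infinitely many points in common with $Z(H_0\circ g)$, and so equals it.
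\end{proof}

\begin{prop}\label{prop:dim}
For every $c>0$ there is a $\delta>0$ with the following property. Let $J$ be a compact interval, $M\geq1$, and $\gamma:J\to\C$ a $C^2$ curve with $|\gamma'|=1$ and $|\gamma''|\leq M$. Suppose that $\gamma$ meets no circle in $\CC(c)$ of radius at least $1/(8M)$. Then $S=\gamma^{-1}(\Bad(c))$ can be covered by $O(t^{-(1-\delta)})$ intervals of length $t$, as $t\to0$.
\end{prop}
\begin{proof}
The idea is that at each scale either $S$ has a hole or $\gamma$ follows a small circle, and that $\gamma$ is too straight to follow a small circle along a large set.

Let $\eta=\eta_0/5$, with $\eta_0$ from Lemma \ref{lemma:sep}, and let $k$ be given by Lemma \ref{lemma:segment} for $\theta=\eta/5$. By Lemma \ref{lemma:finite}, the union of the circles in $\CC(c)$ of radius at least $1/(8M)$ is at positive distance from $\gamma(J)$. After cutting $J$ into finitely many pieces, we may assume that this distance exceeds $2|J|$ and that $M|J|\leq\min\{\eta/5,1/k\}$.

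Ignoring its right endpoint, divide $J$ into $2^m$ half-open intervals of length $r_m=2^{-m}|J|$, the intervals of \textit{generation} $m$. Let $I_m(s)$ be the one containing $s$. Call an interval of generation $m$ \textit{full} if all of its $2^k$ subintervals of generation $m+k$ meet $S$. For $Z\in\CC(c)$ write $d_Z(s,m)=d_Z(\gamma(s),\gamma'(s),r_m)$, and let $a(Z)$ be the least $a\in\Z$ with $|A|2^{-a}|J|\leq\eta$. Since $|A|=|H(1,0)|\geq c$, we have $a(Z)\geq-a_0$ for some $a_0\geq0$ independent of $Z$. We make four observations.

\smallskip
(i) \textit{If $\theta\geq\eta/5$ and $d_Z(s,m)\leq\theta$, then $d_Z(s',m)\leq5\theta$ for all $s'\in I_m(s)$.} Indeed, along this interval $\nabla h\circ\gamma$ varies by at most $2|A|r_m\leq2\theta$, and $\gamma'$ varies by at most $Mr_m\leq\theta$. So $|\nabla h\circ\gamma\pm i\gamma'|\leq4\theta$ there, for one choice of sign. It follows that $|(h\circ\gamma)'|\leq4\theta$ and $|h\circ\gamma|\leq5\theta r_m$.

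\smallskip
(ii) \textit{If $I_m(s)$ is full, then $d_Z(s,m)\leq\eta$ for some $Z\in\CC(c)$.} The tangent segment of length $r_m$ at the left endpoint is within $Mr_m^2+2^{-k}r_m\leq2r_m/k$ of $\Bad(c)$. Apply Lemma \ref{lemma:segment} and (i).

\smallskip
(iii) \textit{Let $G(s)$ be the set of $m\geq0$ such that $d_Z(s,m)\leq\eta$ for some $Z\in\CC(c)$. On a maximal run of consecutive integers in $G(s)$ beginning at $a$, the circle $Z$ is constant, it is determined by the interval $I_a(s)$, and $a=\max\{a(Z),0\}$.} Constancy follows from Lemma \ref{lemma:sep} and the inequality $d_Z(s,m+1)\leq2d_Z(s,m)$. The second claim follows from Lemma \ref{lemma:sep} and (i). For the third, note that $|A|r_m$ is the only term in $d_Z(s,m)$ that grows as $m$ decreases.

\smallskip
(iv) \textit{For given $Z$ and $b$, at most $16\cdot2^{(b-a(Z))/2}$ intervals of generation $b$ contain a point $s$ with $d_Z(s,b)\leq\eta$.} Suppose there is such a point, so that $b\geq a(Z)$. By \eqref{eqn:h} we have $\dist(\gamma(s),Z)\leq2|J|$, so $Z$ has radius $R<1/(8M)$. Also by \eqref{eqn:h}, its center $\zeta$ satisfies $|\gamma(s)-\zeta|\leq2R$. Hence $M|\gamma-\zeta|\leq1/2$ throughout $J$, and $\phi=(h\circ\gamma)/A=|\gamma-\zeta|^2-R^2$ satisfies
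$$
\phi''\geq2-2M|\gamma-\zeta|\geq1.
$$
The points in question have $|\phi|\leq\eta r_b/|A|\leq2^{b-a(Z)+1}r_b^2$. Since $\phi''\geq1$, a set $\{|\phi|\leq t\}$ consists of at most two intervals, each of length at most $4\sqrt t$. The number to be bounded is thus at most $2(4\sqrt2\cdot2^{(b-a(Z))/2}+2)$, which proves (iv).

\smallskip
We now count the intervals of generation $n$ which meet $S$, dividing the points of $S$ into two classes.

First consider the $s\in S$ for which at least $n/100$ of the intervals $I_0(s),\ldots,I_n(s)$ are not full. At least $n/(100k)$ of these generations lie in one residue class $i\bmod k$, with $0\leq i<k$. Fix $i$, and give mass $2^{-i}$ to each interval of generation $i$ meeting $S$. Whenever an interval of generation $m\equiv i$ has received mass, divide it equally among the subintervals of generation $m+k$ meeting $S$. Let $n'\equiv i$ with $n<n'\leq n+k$. Then $I_{n'}(s)$ has mass at least $2^{-n'}(1-2^{-k})^{-n/(100k)}$, while the total mass is at most one. So the first class meets at most
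$$
k2^{n+k}(1-2^{-k})^{n/(100k)}
$$
intervals of generation $n$. (This is the usual mean porosity estimate, cf.\ \cite{KR}.)

For the remaining $s\in S$, the set $G=G(s)\cap\{0,\ldots,n\}$ omits fewer than $n/100$ of the integers $0,\ldots,n$, by (ii). The entropy bound for binomial sums leaves $O(2^{n/10})$ possibilities for $G$. Fix one, and let $\nu_m$ be the number of intervals of generation $m$ containing a point with this $G$. We have $\nu_0\leq1$ and $\nu_{m+1}\leq2\nu_m$. For a maximal run $\{a,\ldots,b\}$ of $G$, (iii) and (iv) give
$$
\nu_b\leq16\cdot2^{(b-a)/2}\nu_a,
$$
with an extra factor $2^{a_0/2}$ if $a=0$. There are at most $n/100+1$ runs, and at most $2n/100$ of the steps $m\to m+1$ are not inside a run. Hence $\nu_n=O(2^{n/2+6n/100})$. Summing over $G$, the second class meets $O(2^{3n/4})$ intervals of generation $n$.

The proposition follows with $\delta=\min\{1/4,\ -\log_2(1-2^{-k})/(100k)\}$.
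\end{proof}

\begin{theorem}\label{thm:rigid}
Let $\gamma$ be a $C^2$ curve in $\Bad$, parametrized by arc length, which does not lie on an anisotropic circle. Then there are a compact interval $J$ and an $\alpha<1$ such that the curvature $\kappa$ of $\gamma$ satisfies
$$
\omega_J(t):=\sup\{|\kappa(s)-\kappa(s')| : s,s'\in J,\ |s-s'|\leq t\}\geq t^{\alpha}
$$
for all small $t>0$. In particular, a curve which is $C^{2,\alpha}$ for every $\alpha<1$ lies in $\Bad$ if and only if it lies on an anisotropic circle.
\end{theorem}
\begin{proof}
We may assume that the domain of $\gamma$ is an open interval. Let $P$ be the closed set of parameters having no neighborhood on which $\kappa$ is constant. If $P$ were empty, $\gamma$ would lie on a circle or line. By Theorem \ref{thm:ae}, this would share infinitely many points with an anisotropic circle, contrary to our assumption. So $P\neq\emptyset$. Since $\kappa$ is continuous, $P$ has no isolated points. Moreover, $\kappa$ is not constant on $P\cap I$ for any open interval $I$ meeting $P$. Otherwise it would be constant on $I$, because each component of $I\setminus P$ has an endpoint in $P\cap I$.

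We claim that for any circle $Z$, of radius $R$ say, the closed set $P\cap\gamma^{-1}(Z)$ is nowhere dense in $P$. If it contained a non-empty set $P\cap I$, then every point of $P\cap I$ would be an accumulation point of zeros of $h\circ\gamma$. By Rolle's theorem, $h\circ\gamma$ and its first two derivatives would vanish there, which gives $\kappa=\pm1/R$. After shrinking $I$ to fix the sign, $\kappa$ would be constant on $P\cap I$. This proves the claim.

By Baire's theorem, there are a $c>0$ and a relatively compact open interval $I$ meeting $P$ such that $\gamma(P\cap I)\subseteq\Bad(c)$. Let $M\geq1$ bound $|\gamma''|$ on $I$. Only finitely many circles in $\CC(c)$ of radius at least $1/(8M)$ meet $\gamma(I)$. By the claim, some point of $P\cap I$ is mapped to none of them. Choose a compact interval $J\subseteq I$ around this point such that $\gamma(J)$ avoids them all.

By Proposition \ref{prop:dim}, $P\cap J$ is covered by $O(t^{-(1-\delta)})$ intervals of length $t$. The set $\kappa(J)$ is an interval of positive length, and $\kappa(J\setminus P)$ is countable. Comparing Lebesgue measures,
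$$
0<|\kappa(J)|=|\kappa(P\cap J)|=O\left(t^{-(1-\delta)}\omega_J(t)\right).
$$
So we may take $\alpha=1-\delta/2$.
\end{proof}

\section*{Non-circular curves of badly approximable numbers}

We show that Theorem \ref{thm:rigid} is sharp. Starting from any smooth closed curve, we replace it by a short arc of an anisotropic circle wherever it passes close to a rational point, and we never change that arc again. Each round of replacements multiplies the bound on the third derivative by an absolute constant, while the ratio between successive scales can be as large as we like. Inserting local solutions of a differential equation by cutoff functions is a familiar device in flexibility arguments, cf.\ \cite{BH}.

\begin{theorem}\label{thm:flex}
Let $\gamma_0$ be a $C^\infty$ closed curve in $\C$, and let $0<\alpha<1$. There are closed $C^{2,\alpha}$ curves, arbitrarily close to $\gamma_0$ in the $C^{2,\alpha}$ norm, all of whose points are badly approximable over $K$.
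\end{theorem}
\begin{proof}
Parametrize $\gamma_0$ by arc length on a circle $\mathbb{T}$, and let $\kappa_0$ be its curvature. For a real function $f$ with $|\kappa_0f|<1$, put $\gamma_f=\gamma_0+if\gamma_0'$. The curvature of $\gamma_f$ is
$$
\frac{\kappa_0|w|^2+(1-\kappa_0f)f''+f'(\kappa_0f)'}{|w|^3},\qquad w=1-\kappa_0f+if'.
$$
The coefficient of $f''$ is positive. Hence $\gamma_f$ lies on a circle or a line if and only if
\begin{equation}\label{eqn:ode}
f'''=\Phi(s,f,f',f'')
\end{equation}
for a certain smooth function $\Phi$. Write $\|f\|_{C^2}=\max_{j\leq2}\|f^{(j)}\|_\infty$. By compactness, we can fix a small $\rho>0$ and an $M_0\geq1$ with the following two properties.
\begin{itemize}
\item For any $s_0$ and any initial values $g(s_0)$, $g'(s_0)$, $g''(s_0)$ in $[-\rho,\rho]$, the solution $g$ of \eqref{eqn:ode} exists for $|s-s_0|\leq\rho$ and satisfies $|g'''|\leq M_0$ there.
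\item If $\|f\|_{C^2}\leq\rho$ and $|s-s'|\leq\rho$, then $\frac12|s-s'|\leq|\gamma_f(s)-\gamma_f(s')|\leq2|s-s'|$.
\end{itemize}
Call a solution $g$ \textit{anisotropic} if $\gamma_g$ lies on an anisotropic circle. The initial values of anisotropic solutions are dense. Indeed, a small change in $g''(s_0)$ ensures that $\gamma_g$ is not straight. By the implicit function theorem, every circle near the circle of $\gamma_g$ then comes from a solution with nearby initial values.

Let $b\geq2$ be an absolute constant, specified below. Choose $N\geq7$ with $N^{1-\alpha}\geq2b$, and put $\ell_n=N^{-n}$ and $M_n=M_0b^n$, so that
\begin{equation}\label{eqn:sum}
M_n\ell_n^{1-\alpha}\leq M_02^{-n}.
\end{equation}
Take $n_0$ so large that $20\ell_{n_0}\leq\rho$ and $M_02^{-n_0}\leq\min\{\rho/2,1/20\}$. Let
$$
K_n=\{p/q : p,q\in\OO,\ 0<|q|^2\leq1/(100\ell_n)\}.
$$
Distinct points of $K_n$ are at least $100\ell_n$ apart.

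Starting from $f_{n_0}=0$ and $Y_{n_0}=\emptyset$, we construct $f_n\in C^\infty(\mathbb{T})$ and sets $Y_n\subseteq\mathbb{T}$, each a finite union of non-degenerate closed intervals, such that the following hold for $n>n_0$.
\begin{itemize}
\item[(a)] $\|(f_n-f_{n-1})^{(j)}\|_\infty\leq M_n\ell_n^{3-j}$ for $0\leq j\leq3$, and $\|f_n'''\|_\infty\leq M_n$.
\item[(b)] $Y_{n-1}\subseteq Y_n$, and $f_n=f_{n-1}$ on $Y_{n-1}$.
\item[(c)] $\gamma_{f_n}$ maps each component of $Y_n$ into an anisotropic circle, and each component of $\mathbb{T}\setminus Y_n$ has length at least $\ell_n$.
\item[(d)] $Y_n$ contains $X_n:=\{s : \dist(\gamma_{f_{n-1}}(s),K_n)<\ell_n/10\}$.
\end{itemize}

Suppose that $f_{n-1}$ and $Y_{n-1}$ have been constructed, and write $\ell=\ell_n$. By (a) and \eqref{eqn:sum}, $\|f_{n-1}\|_{C^2}\leq\rho/2$. If $s,s'\in X_n$ and $|s-s'|\leq20\ell$, then the corresponding points of $K_n$ are less than $41\ell$ apart. They are therefore equal, and $|s-s'|<\ell$. Choose a maximal subset $\{s_i\}$ of $X_n$ with mutual distances greater than $20\ell$. The intervals $[s_i-\ell,s_i+\ell]$ then cover $X_n$. For each $i$ we define an interval $I_i$ and an anisotropic solution $g_i$ on the open $\ell$-neighborhood $W_i$ of $I_i$, as follows.
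\begin{itemize}
\item Suppose that $Y_{n-1}$ meets $[s_i-2\ell,s_i+2\ell]$, say at $t_i$. Put $I_i=[s_i-2\ell,s_i+2\ell]$, and let $g_i$ be the solution with the same initial values as $f_{n-1}$ at $t_i$. Since $W_i$ has length $6\ell<\ell_{n-1}$, the set $Y_{n-1}\cap W_i$ is a single non-degenerate interval. By uniqueness of solutions, $g_i=f_{n-1}$ on it. In particular $g_i$ is anisotropic.
\item Otherwise put $I_i=[s_i-\ell,s_i+\ell]$ and $t_i=s_i$. Let $g_i$ be any anisotropic solution whose initial values at $t_i$ are within $\ell^3$ of those of $f_{n-1}$. Here $Y_{n-1}\cap W_i=\emptyset$.
\end{itemize}
Take smooth functions $\chi_i$, equal to one on $I_i$ and supported in $W_i$, with $\chi_i^{(j)}=O(\ell^{-j})$ for $j\leq3$. Put
$$
f_n=f_{n-1}+\sum_i\chi_i(g_i-f_{n-1}),\qquad Y_n=Y_{n-1}\cup\bigcup_iI_i.
$$
On $W_i$ we have $|g_i'''-f_{n-1}'''|\leq2M_{n-1}$, so Taylor's formula at $t_i$ gives $(g_i-f_{n-1})^{(j)}=O(M_{n-1}\ell^{3-j})$. The $W_i$ are disjoint, and all the implied constants are absolute. By the Leibniz rule there is an absolute constant $b\geq2$ such that
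$$
\|(f_n-f_{n-1})^{(j)}\|_\infty\leq(b-1)M_{n-1}\ell^{3-j},\qquad 0\leq j\leq3.
$$
This fixes $b$ and proves (a). Properties (b) and (d) hold by construction. The smooth function $f_n$ solves \eqref{eqn:ode} on $Y_n$, so each component of $Y_n$ is mapped into one circle or line, and this contains an arc of an anisotropic circle. Finally, $Y_n\cap W_i$ is an interval in both cases. So a component of $\mathbb{T}\setminus Y_n$ either is a component of $\mathbb{T}\setminus Y_{n-1}$ or contains a component of some $W_i\setminus I_i$, which has length $\ell$. This proves (c).

By (a) with $j=2,3$, the $\alpha$-H\"older seminorm of $(f_n-f_{n-1})''$ is at most $2M_n\ell_n^{1-\alpha}$. So by \eqref{eqn:sum} the $f_n$ converge in $C^{2,\alpha}$ to a function $f$ of norm $O(M_02^{-n_0})$, which is as small as we please for large $n_0$.

It remains to show that $z=\gamma_f(s)$ is badly approximable for every $s$. If $s$ lies in some $Y_n$, then $z$ lies on an anisotropic circle by (b) and (c). Suppose that $s$ lies in no $Y_n$. For $n>n_0$ we have
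$$
\|f-f_{n-1}\|_\infty\leq\sum_{m\geq n}M_m\ell_m^3\leq\ell_nM_02^{-n_0}\leq\ell_n/20,
$$
so (d) gives $\dist(z,K_n)\geq\ell_n/20$. Given $p,q\in\OO$ with $|q|$ large, choose $n>n_0$ with $1/(100N\ell_n)<|q|^2\leq1/(100\ell_n)$. Then $|q|^2|z-p/q|\geq1/(2000N)$, and hence $\lambda(z)>0$.
\end{proof}

If $\gamma_0$ is a non-circular ellipse, for instance, the nearby curves produced by Theorem \ref{thm:flex} are strictly convex Jordan curves of non-constant curvature. Combining the last two theorems gives the following.

\begin{cor}\label{cor:modulus}
Let $\omega$ be a modulus of continuity. The set $\Bad$ contains a non-circular compact $C^2$ curve whose curvature has modulus of continuity $O(\omega)$ if and only if there is an $\alpha<1$ such that $\omega(t)\geq t^\alpha$ for all small $t$.
\end{cor}

\section*{Curves of badly approximable vectors over arbitrary number fields}

Let $F$ be a number field of degree $d$ with ring of integers $\OO_F$. Write $F_\R=F\otimes\R=\prod_vF_v$, the product being over the Archimedean places, and put $\|z\|=\max_v|z_v|$. Following \cite{EGL} and \cite{Hi2}, call $z\in F_\R$ \textit{badly approximable} over $F$ if there is a $c>0$ such that
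\begin{equation}\label{eqn:badF}
\|q\|\,\|qz-p\|\geq c\quad\text{for all }p,q\in\OO_F,\ q\neq0.
\end{equation}
Note that $\|q\|\geq1$ for non-zero $q\in\OO_F$.

We identify $SL_2(F_\R)/SL_2(\OO_F)$ with the set of lattices $g\OO_F^2$. Mahler's criterion holds in this space (\cite{EGL}, Theorem 2.2). We also need the following form of Ratner's orbit closure theorem (\cite{Ra}, together with \cite{Sh1}, Proposition 3.2). Let $U$ be a one-parameter unipotent subgroup of $SL_2(F_\R)$, and let $\mathbf{L}$ be the smallest algebraic $\Q$-subgroup of $\operatorname{Res}_{F/\Q}SL_2$ whose real points contain $U$. Then the radical of $\mathbf{L}$ is unipotent, and the closure of the $U$-orbit of the lattice $\OO_F^2$ is its orbit under the identity component $\mathbf{L}(\R)^\circ$.

\begin{lemma}\label{lemma:odd}
If $d$ is odd, then every non-zero semisimple Lie $\Q$-subalgebra $\mathfrak{l}\subseteq\mathfrak{sl}_2(F)$ contains a matrix with eigenvalues $\pm1$.
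\end{lemma}
\begin{proof}
Let $\mathcal{A}\subseteq M_2(F)$ be the unital $\Q$-algebra generated by $\mathfrak{l}$. It is semisimple, since its faithful module $F^2$ is completely reducible by Weyl's theorem. Proper $F$-subalgebras of $\mathfrak{sl}_2(F)$ are solvable, so $F\mathfrak{l}=\mathfrak{sl}_2(F)$ and $F\mathcal{A}=M_2(F)$. The center $E$ of $\mathcal{A}$ is therefore a subfield of $F$. Hence $\mathcal{A}$ is central simple over $E$, and the surjection $\mathcal{A}\otimes_EF\to M_2(F)$ is an isomorphism. A quaternion algebra split by an extension of odd degree is already split, so $\mathcal{A}\cong M_2(E)$. Under this isomorphism $\mathfrak{l}=[\mathfrak{l},\mathfrak{l}]$ lies in $\mathfrak{sl}_2(E)$.

Now $\mathfrak{l}\otimes\C$ generates $\mathcal{A}\otimes\C\cong M_2(\C)^{[E:\Q]}$. Its projections to the factors are thus surjections onto $\mathfrak{sl}_2(\C)$ which are pairwise inequivalent as representations. Automorphisms of $\mathfrak{sl}_2(\C)$ are inner, so these surjections have distinct kernels. It follows that $\dim\mathfrak{l}\geq3[E:\Q]$. So $\mathfrak{l}$ is all of $\mathfrak{sl}_2(E)$, which contains $\operatorname{diag}(1,-1)$.
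\end{proof}

\begin{theorem}\label{thm:fields}
If $d$ is even, then $F_\R$ contains a non-constant real algebraic arc all of whose points are badly approximable over $F$. If $d$ is odd, then on any rectifiable curve in $F_\R$ almost no point is badly approximable over $F$.
\end{theorem}
\begin{proof}
\textit{Even degree, with a real place.} There are at least two real places, so we can choose a set $S$ of Archimedean places with $\sum_{v\in S}[F_v:\R]=d/2$. (The role of this threshold for coordinate directions is visible in \cite{EGL}, Theorem 1.1 and \S4.2.) We claim that $z$ is badly approximable if $z_v=0$ for $v\in S$ and $z_v\neq0$ for $v\notin S$. Let $q\neq0$ and $t=\|q\|\|qz-p\|$. If $p=0$, then
$$
1\leq|N_{F/\Q}(q)|^{2/d}\leq\|q\|\max_{v\notin S}|q_v|\leq t/\min_{v\notin S}|z_v|.
$$
If $p\neq0$, then $|p_v|\leq t/\|q\|$ for $v\in S$ and $\|p\|\leq\|q\|(\|z\|+t)$, so that
$$
1\leq|N_{F/\Q}(p)|^{2/d}\leq t(\|z\|+t).
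$$
In both cases $t$ is bounded away from zero. The set of these $z$ contains line segments.

\smallskip
\textit{Totally complex fields.} Complex conjugation permutes the embeddings of $F$ in cycles of length two. By Chebotarev's theorem, there are two rational primes above which every place of $F$ has local degree two. Let $\mathcal{B}$ be the quaternion algebra over $\Q$ ramified exactly at these primes. It is a division algebra with $\mathcal{B}\otimes\R\cong M_2(\R)$. It is split by every completion of $F$, hence by $F$, so we may view it inside $\mathcal{B}\otimes F\cong M_2(F)$. The elements of norm one in the order $\mathcal{B}\cap M_2(\OO_F)$ form a cocompact lattice in the norm one group of $\mathcal{B}\otimes\R$ (see \cite{MR}, Chapters 7 and 8, for these facts).

By the Skolem--Noether theorem at each place, this norm one group is $gSL_2(\R)g^{-1}$ for some $g\in SL_2(F_\R)$, where $SL_2(\R)$ is embedded diagonally. By cocompactness, the vectors $hg^{-1}(p,q)$ with $h\in SL_2(\R)$ and $(p,q)\in\OO_F^2\setminus\{0\}$ are bounded away from zero. Write $(x,y)=g^{-1}(p,q)$ and take $h(x,y)=(e^t(x-sy),e^{-t}y)$. Optimizing in $t$, we find a $c'>0$ with
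$$
\|y\|\,\|x-sy\|\geq c'\quad\text{for all }s\in\R.
$$
Let $z=(g_v\cdot s)_v$, excluding the finitely many $s$ for which a coordinate is infinite. Then $x-sy$ is a fixed multiple of $p-qz$ by an element of $F_\R$, and $\|y\|=O(\|q\|+\|p-qz\|)$. This gives \eqref{eqn:badF}. As $s$ varies, $z$ traces a non-constant rational curve.

\smallskip
\textit{Odd degree.} Suppose the assertion fails. Then for some $c>0$, the vectors satisfying \eqref{eqn:badF} occupy a set of positive measure on a curve parametrized by arc length. Let $z$ be the image of a density point at which the curve has a derivative $u\neq0$. As $r\to0$, consider the lattices
$$
\{((p-qz)/\sqrt r,\ q\sqrt r) : p,q\in\OO_F\}.
$$
For each real $s$ there are vectors $z+r(su+o(1))$ satisfying \eqref{eqn:badF}. So the lattice points $(x,y)$ with $q\neq0$ satisfy $\|y\|\|x-(su+o(1))y\|\geq c$, and the other non-zero lattice points satisfy $\|x\|\geq r^{-1/2}$. By Mahler's criterion, these lattices accumulate at a point of the compact set
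$$
\Omega=\{\Lambda : \|y\|\,\|x-suy\|\geq c\text{ for all }s\in\R\text{ and }(x,y)\in\Lambda\setminus\{0\}\}.
$$
Thus $\Omega$ is non-empty. It is invariant under $a_t=\operatorname{diag}(e^t,e^{-t})$ and under $\exp(sX)$ for $s,t\in\R$, where $X(x,y)=(uy,0)$.

Let $\Lambda=g\OO_F^2\in\Omega$. Apply Ratner's theorem to $U=g^{-1}\exp(\R X)g$, and let $\mathfrak{l}\subseteq\mathfrak{sl}_2(F)$ be the Lie algebra of $\mathbf{L}$. The $\mathbf{L}(\R)^\circ$-orbit of $\OO_F^2$ lies in the compact set $g^{-1}\Omega$. If $\mathfrak{l}$ were semisimple, Lemma \ref{lemma:odd} would give a one-parameter subgroup of $\mathbf{L}(\R)^\circ$ contracting a non-zero vector of $\OO_F^2$ to zero, which is impossible. So the radical of $\mathfrak{l}$ is non-zero, and it consists of nilpotent matrices. By Engel's theorem their common kernel is an $F$-line in $F^2$. This line is preserved by $\mathfrak{l}$. Hence $\mathfrak{l}$ is solvable, equals its radical, and annihilates the line. Since $0\neq g^{-1}Xg\in\mathfrak{l}\otimes\R$, it follows that
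$$
\Lambda_0=\Lambda\cap\ker X
$$
is an $\OO_F$-module of rank one, that is, a discrete group of rank $d$.

Let $\psi(\Lambda)\in(0,\infty)$ be the covolume of $\Lambda_0$ in its real span. This is a Borel function on $\Omega$, because there are only countably many $F$-lines. We have $(a_t\Lambda)_0=a_t\Lambda_0$. The eigenvalues of $a_t$ on the real exterior power $\bigwedge^dF_\R^2$ are $e^{(2j-d)t}$ for $0\leq j\leq d$, and no exponent $2j-d$ vanishes since $d$ is odd. So for every $\Lambda\in\Omega$, the quantity $\psi(a_t\Lambda)$ tends to $0$ or to $\infty$ as $t\to\infty$. On the other hand, the compact set $\Omega$ carries an $a_t$-invariant probability measure, and some set $\{T^{-1}\leq\psi\leq T\}$ has positive measure. This contradicts the Poincar\'e recurrence theorem.
\end{proof}

\end{document}
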